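\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amscd}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mytheorem}{Theorem}[subsection]
\newtheorem{corollary}[mytheorem]{Corollary}
\newtheorem{lemma}[mytheorem]{Lemma}
\newtheorem{proposition}[mytheorem]{Proposition}
\def\CC{{\mathbb C}}\def\FF{{\mathbb F}}\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}\def\Gm{{\mathbb G}_m}\def\PP{{\mathbb P}}
\def\A{{\mathcal A}}\def\cL{{\mathcal L}}\def\cE{{\mathcal E}}
\def\fl{{\mathfrak l}}\def\fm{{\mathfrak m}}\def\fn{{\mathfrak n}}
\def\fg{{\mathfrak g}}\def\bp{{\mathbf p}}\def\bV{{\mathbf V}}
\def\La{\Lambda}\def\et{\text{\rm\'et}}
\DeclareMathOperator{\coh}{H}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Syn}{Syn}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
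\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[The Main Conjecture with arbitrary reduction]{The Iwasawa Main Conjecture for abelian varieties over function fields with arbitrary reduction and ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Main Conjecture for every abelian variety over a global field of characteristic $p$ and every $p$-adic Lie extension ramified at finitely many places. Nothing is assumed about the reduction at any place. The $p$-adic $L$-function is obtained from Hasse--Weil $L$-values as a limit over highly ramified twists.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper establishes a Main Conjecture for abelian varieties over function fields in which both the reduction of the variety and the ramification of the tower are arbitrary. Let $K$ be the function field of a curve $C/\FF_q$ of genus $\kappa$ and characteristic $p$. Let $A/K$ be an abelian variety of dimension $g$ with N\'eron model $\A$, and put $\delta:=-\deg\Lie(\A)$. Let $S$ be a finite set of places. Let $L/K$ be a Galois extension, unramified outside $S$, whose group $\Gamma$ has an open pro-$p$ subgroup. Put $O:=\ZZ_p[\zeta_p]$, $\pi:=\zeta_p-1$ and $\La:=O[[\Gamma]]$. We identify $\bar\QQ_p$ with $\CC$. The residue field $k_v$ has $q_v=p^{f_v}$ elements. Euler factors are formed with geometric Frobenius elements $\Fr_v$, and these correspond to uniformizers under reciprocity.

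On the algebraic side, let $X(A/L)$ be the Pontryagin dual of
$$\Sel(A/L):=\ker\Big(\coh^1_{\rm fl}(L,A[p^\infty])\to\prod_{w\nmid S}\coh^1(L_w,A)\times\prod_{w\mid S}\coh^1(L_w,A[p^\infty]^{\et})\Big).$$
For $S=\emptyset$ this is the classical Selmer group. The condition at $S$ is of Greenberg's type \cite{Gr}, but the \'etale quotient is taken over the \emph{field} $K$, so it is available for every kind of reduction. At an infinitely ramified place of good ordinary or multiplicative reduction it is the Kummer condition, whereas at such a place of good supersingular reduction the Kummer condition is vacuous. (Both facts follow as in \cite{CG}; we do not use them.)

We call $A$ \emph{ordinary} if its generic fibre is. In that case $A[p^\infty]^0=\rho_A\otimes\mu_{p^\infty}$ over $K$, for a Galois representation $\rho_A$ on $\ZZ_p^g$. Let $\alpha_v$ be the character $\det\rho_A$ of $K_v^\times$; it may be infinitely ramified. Let $h_v$ be the order at $v$ of the Hasse invariant, that is, of the determinant of the $p$-th power map on $\Lie(\A)$. If $A$ is not ordinary, put $\alpha_v:=1$ and $h_v:=0$.

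The letter $\eta$ denotes a character of order $p$ unramified outside $S$, and $d_v$ its Swan conductor at $v$. We write $\eta\to\infty$ if $d_v\to\infty$ for every $v\in S$. Fix non-trivial additive characters $\psi_v$ of $K_v$. Choose $\beta_v\in K_v^\times$ with $\eta(1+y)=\psi_v(\beta_vy)$ for $\ord_v y>d_v/2$, and put
$$\tau_v(\eta):=\sum_{y\in\beta_vO_v^\times/(1+\fm_v^{d_v+1})}\eta(y)\psi_v(y).$$
For an Artin representation $\rho$ of dimension $r$, unramified outside $S$, define
\begin{multline}\label{e:Lstar}
L^*(\rho,\eta):=q^{r(\delta+g(\kappa-1))}\,L(A,\rho\otimes\eta,1)\\
\times\prod_{v\in S}\big(\pi^{-f_vh_v}\tau_v(\eta)^g\alpha_v(\beta_v)\big)^r\det\rho(\beta_v)^g .
\end{multline}

\begin{theorem}\label{t:limit} Suppose $S\ne\emptyset$. For every $\rho$ the $p$-adic limit
$$\cL(\rho):=\lim_E\frac1{|E|-1}\sum_{1\ne\eta\in E}L^*(\rho,\eta)$$
exists. Here $E$ runs over finite groups of characters of exponent $p$, unramified outside $S$, with $|E|\to\infty$ and $\eta\to\infty$ uniformly on $E-\{1\}$. Moreover
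\begin{equation}\label{e:interp}
\cL(\rho\otimes\eta)-L^*(\rho,\eta)\longrightarrow0\qquad(\eta\to\infty).
\end{equation}
\end{theorem}

Such groups $E$ exist: use Artin--Schreier equations whose pole orders at each $v\in S$ are large, distinct and prime to $p$. The same averaging recovers any element of an Iwasawa algebra from its values. For $S=\emptyset$ we put $\cL(\rho):=q^{r(\delta+g(\kappa-1))}L(A,\rho,1)$. For commutative towers our main result reads as follows.

\begin{theorem}\label{t:summary} Let $A/K$ be any abelian variety. Let $L/K$ be any $\ZZ_p^d$-extension, $d\ge1$, which is unramified outside $S$ and in which no place of $S$ splits completely. There is a unique $\cL_{A/L}\in Q(\La)$ with $\omega(\cL_{A/L})=\cL(\omega)$ for all characters $\omega$ of $\Gamma$ of finite order. It satisfies
$$\cL_{A/L}\equiv\star_{A,L}\cdot c_{A/L}\mod\La^\times,$$
where $c_{A/L}$ generates the characteristic ideal of $X(A/L)$, and is $0$ if this module is not torsion.
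\end{theorem}

One can always take for $S$ the ramification locus. The non-zero factor $\star_{A,L}$ is made of Tamagawa numbers and torsion points, and is given in \eqref{e:star}.

\subsubsection*{A closer look at the results}
In \S\ref{su:selmer} we define a Selmer complex $P(\La)$. It depends on an auxiliary set $Z$ of places, which contributes an explicit non-zero Euler factor $e_Z(\rho)$. A \emph{basis} of a perfect complex is a trivialization of its determinant. It assigns to each $\rho$ a number $[P(\rho)]$, the torsion (\S\ref{ss:bases}). Theorems \ref{t:limit} and \ref{t:summary} come from the following non-commutative Main Conjecture, stated in the manner of Fukaya and Kato \cite{FK}.

\begin{theorem}\label{t:nc} Let $A$, $S$ and $L$ be as in the first paragraph.
\begin{enumerate}
\item If $A$ is ordinary or $S=\emptyset$, then $P(\La)$ is perfect and has a basis with $[P(\rho)]=e_Z(\rho)\cL(\rho)$ for every Artin representation $\rho$ of $\Gamma$. If $S\neq\emptyset$, this means that $P(\La)$ is given by a square matrix $\Theta$ over $\La$ with $\det\rho(\Theta)=e_Z(\rho)\cL(\rho)$.
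\item If $A$ is not ordinary and $S\ne\emptyset$, then $\cL(\rho)=0$ for every $\rho$, and $X(A/L)$ is not finitely generated.
\end{enumerate}
\end{theorem}

In case (2) both sides in Theorem \ref{t:summary} vanish. On the other hand, suppose that $A$ has good ordinary reduction outside $S$ and that $L$ contains the arithmetic $\ZZ_p$-extension $K_\infty$. Then both sides are non-zero, whatever the reduction at $S$ (Proposition \ref{p:nonzero}). We do not decide for which other pairs $(S,L)$ the module $X(A/L)$ is torsion.

The case of Theorem \ref{t:summary} with $S=\emptyset$ and $A$ semistable is the main theorem of Lai, Longhi, Tan and Trihan \cite{LLTT}. The same authors treat constant ordinary varieties in \cite{LLTT2}, and \cite{LLSTT} determines the $\mu$-invariant over $K_\infty$ for Jacobians. Trihan and Vauclair \cite{TV2} study semistable varieties in unramified Lie extensions. For ramified $\ZZ_p^d$-extensions, Tan \cite{Tan} constructs a $p$-adic $L$-function when $A$ is an elliptic curve with ordinary reduction at $S$. Then $h_v=0$, $\alpha_v$ is unramified, and \eqref{e:Lstar} has the shape of his interpolation formula. Tan, Trihan and Tsoi \cite{TTT} prove his conjecture for semistable curves, under a hypothesis on $\mu$-invariants. Equivariant leading term formulae for finite extensions with restricted ramification are in \cite{BKK,KTTT}.

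The proof works modulo $p^m$. We approximate $L$-values by determinants of finite syntomic complexes, which differ from the Selmer complex by local terms. The main point is that, after a highly ramified twist, the local term at $v\in S$ is killed by a small power of $p$. Its determinant is then nearly a function of $\rho_A$ modulo $p^m$. We identify this function with a product of Gauss sums, by deforming $\rho_A$ to representations of finite image. The syntomic method is that of Kato and Trihan \cite{KT}. We also borrow Dwork's operator and estimates \cite{Dw}, Anderson's proof of the trace formula \cite{An}, and Deligne's use of highly ramified twists \cite{De}. Section \ref{s:local} is an asymptotic counterpart, in equal characteristic, of the local $\varepsilon$-isomorphisms of \cite{FK}.

\section{Syntomic cohomology and lattices}

\subsection{The cohomology}

\subsubsection{Liftings} Choose $x\in K$ with $dx\ne0$ and with a simple zero at each $v\in S$. Let $Z$ be a finite non-empty set of places disjoint from $S$, and put $\Sigma:=S\cup Z$ and $U:=C-\Sigma$. We take $Z$ so large that $x\colon U\to\Gm$ is \'etale, $A$ has good reduction on $U$, and $\Lie(A)$ and $\Lie(A^t)$ are free on $U$. Let $R$ be the $p$-adically complete lifting of $\mathcal O(U)$, with Frobenius $\varphi(x)=x^p$ and derivation $\partial=x\,d/dx$. For $v\in\Sigma$ these extend to the Cohen ring $R_v$ of $K_v$, which is the $p$-adic completion of $W(k_v)((z))$. Here $z$ is a parameter on a lifting of $C$, and $z=x$ if $v\in S$.

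An element of $R_v$ has \emph{rate} $\le c$ if, for all $k\ge1$, its $z$-adic order modulo $p^k$ is $\ge-ck$. A product of $j$ such elements has order $\ge-c(j+k)$ modulo $p^k$. The elements of finite rate are the overconvergent ones. They form a henselian discrete valuation ring with residue field $K_v$, stable under $\varphi$ and $\partial$, and its formation commutes with finite separable extensions \cite{Ma}.

Let $O'$ denote the ring of integers of a variable finite extension of $\QQ_p(\zeta_p)$. A representation $\sigma$ of $\pi_1(U)$ on a free right module over a compact ring $B$ has an \'etale $(\varphi,\nabla)$-module $M(\sigma)$. For infinite $B$, all constructions are limits over finite quotients. We use local commutative rings $B$, and group rings with their regular representations. In both cases $M(\sigma)_v$ is free over $R_v\hat\otimes B$. If $\sigma$ has finite image, there is a basis in which $\varphi$ and $\nabla$ are overconvergent. At $v\in Z$ our $\sigma$ are unramified, and we use a horizontal basis, in which the matrix of $\varphi$ is constant.

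\subsubsection{The syntomic complex} Let $D$ be the covariant Dieudonn\'e module of $A$ over $R$, and $\Fil$ the kernel of $D\to\Lie(A)$. We write $\nabla$ for $\nabla_\partial$, so that $\nabla\varphi=p\varphi\nabla$. Choose $D=D_0\oplus D_1$, with bases $e_1,\dots,e_g$ and $e_{g+1},\dots,e_{2g}$, such that $\Fil=pD_0\oplus D_1$. Since $D[1/p]$ is overconvergent \cite[\S4]{KT}, we can choose the $e_i$ so that $\varphi$ and $\nabla$ have overconvergent matrices. Let $\bp$ act as $p$ on $D_0$ and as $1$ on $D_1$. Then $F:=p^{-1}\varphi\bp$ preserves $D$ and has bijective linearization. For $M=D\otimes M(\sigma)$, let $\Syn(M)$ be the total complex, in degrees $0,1,2$, of
$$\begin{CD}M@>{\bp-F}>>M\\@V{\nabla\bp}VV@VV{\nabla}V\\M@>{1-\varphi}>>M.\end{CD}$$
Its $1$-cocycles are the pairs $(a,b)$ with $\nabla a=(1-\varphi)b$. The definition applies to any $p$-divisible group. For $\mu_{p^\infty}$ one has $M=M(\sigma)$, $\bp=p$ and $F=\varphi$.

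\begin{mytheorem}[{\cite[Theorem 1.1]{TV1}}]\label{t:comp} Let $G$ be a $p$-divisible group over a smooth affine curve over $\FF_p$ or over a local field of characteristic $p$. Then $\Syn(D(G))/p^m$ computes the flat cohomology of $G[p^m]$. The isomorphism comes from one of complexes of sheaves, functorial in $G$ and in the base.
\end{mytheorem}

The reference takes $p$ odd. For $p=2$ we rely on the description of flat cohomology by $F$-gauges in \cite{Mo}; no other step depends on the parity of $p$. The isomorphism can be twisted by $\sigma$. It respects connecting maps and turns corestriction into trace.

Put $t:=1+T$. Replacing $\varphi,F$ by $t\varphi,tF$ amounts to twisting by an unramified character with values in $\ZZ_p[[T]]^\times$. This twist is understood whenever the coefficient ring contains $T$.

\subsubsection{Lattices} Suppose $p^mB=0$. Given a basis of $M_v$ compatible with $D_0\oplus D_1$, let $\fl_v(n)$ be the set of elements whose coordinates have order $\ge n$. We call $\fl_v=\fl_v(n)$, $n>0$, \emph{small} if
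$$F\fl_v(i)\subset\fl_v(3i/2)\quad(i\ge n/2),\qquad\nabla\fl_v(i)\subset\fl_v(i/2)\quad(i\ge n).$$
This holds for large $n$. If the data have rate $\le c$, it holds once $n$ exceeds an absolute multiple of $cm$. Let $\Syn(\fl_v)$ be the subcomplex with $\fl_v(n)$ in the first row and $\fl_v(n/2)$ in the second. Its second row is acyclic. For a family $\fl=(\fl_v)_{v\in\Sigma}$ put
$$H(\fl):=\Big(\bigoplus_v M_v/\fl_v\Big)\Big/M,\qquad P(\fl):=\mathrm{fibre}\Big(\Syn(M)\to\bigoplus_v\Syn(M_v)/\Syn(\fl_v)\Big).$$
We always take the lattices so deep that, modulo the radical of $B$, they define vector bundles on $C$ without sections. Then $H(\fl)$ is finitely generated and projective. The two rows of $P(\fl)$ are given by $\bp-F$ and $1-\varphi$ on modules of this kind, in degrees $1,2$ and $2,3$ respectively. For local commutative $B$, let $N(\fl)$ be the rank of the $D_0$-part of $H(\fl)$.

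\subsection{Determinants}

\subsubsection{Based complexes}\label{ss:bases} We use the determinant functor of \cite[\S1.2]{FK}. The bases of a perfect complex over a semilocal ring $B$, if there are any, form a torsor under $K_1(B)$, which is a quotient of $B^\times$. Bases are compatible with change of rings, and bases of two terms of an exact triangle give a basis of the third. The cone of an endomorphism of a finitely generated projective module has a canonical basis. Hence so has $P(\fl)$. A based complex $P$ of amplitude $[1,2]$ is represented by a square matrix. If $B$ is commutative, its determinant is the \emph{torsion} $[P]$.

Let $\cE$ be the $p$-adic completion of $O'[[T]][1/T]$. It is a discrete valuation ring, in which polynomials in $t$ or in $t^{-1}$ with constant term $1$ are units. Let $P$ be a based complex of amplitude $[1,2]$ over $\cE/p^m$. An \emph{approximate torsion} of $P$ is the determinant of a lifting to $\cE$ of a representing matrix. We say that $P$ has \emph{exponent} $\le a$ if $p^a\coh^2(P)=0$. Congruences modulo real powers of $p$ are meant in terms of the valuation $v_p$.

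\begin{lemma}\label{l:approx} Let $P'\to P''\to P$ be a triangle of such based complexes, with $P'$ of exponent $\le a<m$. Any two approximate torsions of $P'$ have ratio $\equiv1\bmod p^{m-a}$. If $y',y''$ are approximate torsions of $P',P''$, then $y''/y'$ is the determinant of a matrix which represents $P$ modulo $p^{m-a}$.
\end{lemma}

\begin{proof} Representing matrices differ by identity blocks and by changes of bases of total determinant $1$. So any one of them, of positive size, yields all approximate torsions. If $X'$ lifts a matrix of $P'$, then $p^aX'^{-1}$ is integral, whence the first claim. For the second, represent $P''$ by a block triangular matrix, lift it, and take the Schur complement of the block lifting $P'$.
\end{proof}

\subsubsection{The trace formula} Let $\sigma$ be defined over $O'$. Modulo $p^m$, the polynomial $\det(1-t\varphi\,|\,H(\fl))$ is the same for all small $\fl$. These polynomials define a series $\Delta(t)\in O'[[t]]$. Put $L_U(M,t):=\prod_{y\in U}\det_{O'}(1-t\varphi\,|\,M_y)^{-1}$, where $M_y$ is the fibre at the Teichm\"uller point over $y$. For $M=D\otimes M(\rho)$ and $t=p^{-s}$, this is $L(A,\rho,s)$ without its factors at $\Sigma$.

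\begin{lemma}\label{l:trace} We have $L_U(M,t)=\Delta(t)/\Delta(pt)$.
\end{lemma}

\begin{proof} This is Dwork's formula, and we follow \cite{An}. Removing $y$ from $U$ multiplies $\Delta$ by the determinant of $1-t\varphi$ on the completion of $M$ at $y$. The parameter $s=x-[x(y)]$ satisfies $\varphi^{f_y}(s)\equiv q_ys\bmod s^2$, so this factor is $\prod_{k\ge0}\det(1-p^kt\varphi\,|\,M_y)$. Thus the ratio of the two sides is independent of $U$. If $U$ has no point of degree $\le k$ over $\FF_p$, we can write $1=\sum a_i(b_i-\varphi^kb_i)$ in $R$. Then $\varphi^k=\sum[b_i,a_i\varphi^k]$ has trace zero. Hence the ratio is $1$ modulo every power of $t$.
\end{proof}

\begin{proposition}\label{p:fredholm} Suppose that at each $v$ the element $\varphi(z)/z^p$ and the matrices of $F$ and $\nabla$ have rate $\le c_v$, with $c_v\geq1$. If $\fl_v=\fl_v(n_v)$ and $n_v/(c_vm)$ exceeds an absolute constant, then $p^{N(\fl)}L_U(M,t/p)$ is an approximate torsion of $P(\fl)$ over $\cE/p^m$.
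\end{proposition}

\begin{proof} The second row of $P(\fl)$ has determinant $\Delta(t)$, a unit. By Lemma \ref{l:trace} it suffices to lift $\bp-tF$ on $H(\fl)$ to a matrix of determinant $p^{N(\fl)}\Delta(t/p)$.

Over $O'$, a topological basis of $(\bigoplus M_v)/M$ consists of a \emph{head}, lifting a basis of $H(\fl)$, and a \emph{tail}, made of monomials of exponent $i\ge n_v$ at each $v$. By the hypothesis, $F$ sends a tail monomial into
$$\fl_v(3i/2)+p^{\lceil(m+6)i/n_v\rceil}M_v .$$
Give this monomial the weight $4i/n_v$, and give the head the weight $0$. To the valuation of each matrix entry, add the weight of the target and subtract that of the source. This does not change products along closed paths. An entry leaving the head then has valuation $\ge0$. An entry leaving the tail has valuation $\ge2i/n_v$ if its target lies in $\fl_v(3i/2)$, and $\ge(m+2)i/n_v$ otherwise.

So the Fredholm expansions converge. Every closed path which meets the tail contains an entry of the last kind, and $\bp^{-1}$ costs at most one factor $p$ at each step. Hence $\det(1-t\bp^{-1}F)$ on the tail is $\equiv1\bmod p^m$, and the Schur complement of the tail in $\bp-tF$ is congruent to the head block modulo $p^m$. Absorbing the former unit in a row of the latter matrix gives the lifting.
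\end{proof}

\subsection{Local points}\label{su:points} Let $v\in\Sigma$. Choose formal coordinates on $A/K_v$ whose tangent basis is the image of $e_1,\dots,e_g$. Let $V_v(n)$ be the set of points with coordinates of order $\ge n$. For $n\ge n_0$, and over every unramified extension, these are torsion-free subgroups of $\A(\fm_v)$. Their successive quotients are $g$ copies of the residue field, and $pV_v(n)\subset V_v(3n/2)$. Let $\La_v$ be the Iwasawa algebra of the unramified $\ZZ_p$-extension of $K_v$, and $\bV_v(n)$ the limit of these groups under norms. It is a product of copies of $\La_v$. In this subsection $\fl_v(n)$ refers to the basis $e_i$.

\begin{lemma}\label{l:kummer} There is a constant $c$ with the following property. For $n\ge cm$, over every finite unramified extension of $K_v$, the groups $V_v(n)$ and $\coh^1(\Syn(\fl_v(n)))$ have the same image in $\coh^1_{\rm fl}(K_v,A[p^m])$.
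\end{lemma}

\begin{proof} Below, $c$ stands for constants independent of $m$, $n$ and the unramified extension. Let $K'/K_v$ be a finite Galois extension over which $A$ is semistable, with parameter $z'$ and residue field $k'$. Orders stay normalized on $K_v$. The formal group $G$ of the N\'eron model over $K'$ is $p$-divisible; let $s=(s_i)$ be coordinates on it. The tautological point gives an extension of $\QQ_p/\ZZ_p$ by $G$ over $k'[[z',s]]$, split along $s=0$. Evaluate its crystal on $W(k')[[z',s]]$, with the Frobenius $\varphi_0$ that raises the variables to the $p$-th power. Lift $1$ to an element $e\in\Fil$ agreeing with the splitting at $s=0$. Then $a_{\rm univ}:=(1-\varphi_0/p)e$ and $\nabla_{z'}e$ vanish at $s=0$, and there $\partial a_{\rm univ}/\partial s_i=\nabla_{s_i}e$. By Grothendieck--Messing theory, the image of this vector in $\Lie(G)$ is $\partial/\partial s_i$, up to a universal sign which we suppress.

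Let $y$ be a point of $G$ with coordinates of order $\ge n$, and lift them to $\tilde s_i$ of order $\ge n$. In the Kummer cocycle $(a,b)$ of $y$, the term $b$ is the pull-back of $\nabla e$. Taylor's formula for a change of Frobenius gives
$$a=a_{\rm univ}(\tilde s)-\sum_{J\ne0}\frac{u^J}{p\,J!}\,\varphi_0(\nabla^Je)(\tilde s),\qquad u:=\big(\varphi(z')-z'^p,\ \varphi(\tilde s_i)-\tilde s_i^{\,p}\big).$$
Since $F$-isocrystals are convergent, the $J$-th term is divisible by $p^{|J|/2-c}$. So only terms with $|J|=O(m)$ matter. Each of them contains a factor $\tilde s_i^{\,p}$ or $\varphi(\tilde s_i)-\tilde s_i^{\,p}$. Hence, modulo $p^m$:
\begin{itemize}
\item[$(*)$] $a$ and $b$ have order $\ge n-cm$, and the image of $a$ in the Lie algebra agrees with the coordinates of $y$ up to order $2n-cm$.
\end{itemize}
The map from the Dieudonn\'e module of $G$ to that of $A$ is overconvergent, by full faithfulness \cite{Ke}. So $(*)$ holds in the basis $e_i$. The norm from $K'$ to $K_v$ is a submersion whose derivative is the trace. Thus every $y\in V_v(n)$ is the norm of a point of order $\ge n-c$. Taking traces of cocycles, we get $(*)$ over $K_v$.

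Write $a=a_0+\bp\nu$, with $a_0\in\fl_v(n)$ and $\ord\nu\ge n-cm$. Subtracting the coboundary of $\nu$ gives $(a_0+F\nu,\,b-\nabla\bp\nu)$. For $n/m$ large, this cocycle lies in $\Syn(\fl_v(n))$ and has the same leading term in the Lie algebra as $y$. This proves one inclusion.

Conversely, take a cocycle in $\Syn(\fl_v(n))$. Subtract a Kummer cocycle with the same leading term, and then a coboundary as above. The result lies in $\Syn(\fl_v(n+1))$, because $b=(1-\varphi)^{-1}\nabla a$. Iterating gives a convergent series of points, and the Kummer cocycle of its sum differs from the given cocycle by a limit of coboundaries. But the coboundaries form a closed set. Indeed, $\ord F\nu=p\ord\nu+O(1)$ for fixed $m$, so $\bp-F$ is a proper map.
\end{proof}

\begin{corollary}\label{c:kummer} For $m$ large and $n=\lceil cm\rceil$, the complex $\Syn(\fl_v(n))$ with coefficients in $\La_v/p^m$ is isomorphic to $(\bV_v(n)/p^m)[-1]$ in the derived category, compatibly with the maps to $\Syn(M_v)$.
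\end{corollary}

\begin{proof} The group $A[p](K_v^{\rm ur})$ is finite, so $\bp-F$ is injective on $\fl_v(n)/p$ for large $n$. Hence the complex is $Y_v[-1]$ with $Y_v$ projective. By Lemma \ref{l:kummer}, $Y_v$ and $\bV_v(n)/p^m$ have the same image in $\coh^1$. The $p$-power torsion in the quotient of $\varprojlim A(K_v^{(j)})$ by $\bV_v(n)$, where $K_v^{(j)}$ runs over the unramified layers, is killed by $p^{O(\log n)}$. So $\bV_v(n)/p^m$ is a projective cover of that image. Therefore $Y_v\simeq\bV_v(n)/p^m\oplus Y_v'$, with $Y'_v$ mapping to zero.

Do this at all $v\in\Sigma$ and reduce to $\FF_p$. Then $P(\fl)$ is the sum of $\bigoplus Y'_v\otimes\FF_p[-1]$ and of the classical Selmer complex $P^{\rm cl}$ with local conditions $V_v(n)$. The Euler characteristic of $P(\fl)$ is visibly zero. By global duality \cite[\S2.5]{KT}, that of $P^{\rm cl}$ is the difference of the Selmer coranks of $A^t$ and $A$, which is zero too. Hence $Y_v'=0$.
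\end{proof}

\section{Local constants}\label{s:local}

In this section we fix $v\in S$ and write $K_v=k((x))$, $f=f_v$ and $d=d_v$. Let $G_v$ be the absolute Galois group of $K_v$; it has $p$-cohomological dimension $1$. We take $\psi_v(y)=\zeta_p^{\Tr\operatorname{Res}(y\,dx/x)}$. The $p$-divisible group is $\mu_{p^\infty}$, so $M=M(\sigma)$ for a representation $\sigma$ of $G_v$. Our aim is to compute the torsion of
$$Q(\sigma,\fl):=\Syn(M_v)/\Syn(\fl).$$

\subsection{A basis of the local complex}

\subsubsection{Extension to $\Gm$} By the theorem of Katz and Gabber \cite[1.4.1]{Ka}, the map $G_v\to\pi_1(\Gm/k)$ at $x=0$ has a retraction which is tame at $\infty$. We use it to extend $\sigma$ to $\Gm$. Let $\fl_\infty\subset M_\infty$ consist of the sections that vanish at $\infty$ on a tame covering trivializing inertia. It is stable under $\varphi$ and $\nabla$, even in characteristic zero, and $\varphi$ strictly increases the order of vanishing on it. We use it in both rows. For a small lattice $\fl$ at $0$ we thus get $H(\fl)$, $N(\fl)$ and $P(\fl)$. Proposition \ref{p:fredholm} applies, with no tail at $\infty$.

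Let $M^\flat\subset M$ be the module of global sections lying in $\fl_\infty$. There is a triangle
\begin{equation}\label{e:KG}Q(\sigma,\fl)[-1]\longrightarrow P(\fl)\longrightarrow\Syn(M^\flat).\end{equation}
Let $\Psi$ be the left inverse of $\varphi$ which kills $x^i\varphi(M)$ for $0<i<p$. It preserves $M^\flat$. On $\ker\Psi$ we have $\nabla^{p-1}\equiv1\bmod p$, so $\nabla$ is bijective there. Applying $\Psi$ to the right-hand column, we see that $\Syn(M^\flat)$ is quasi-isomorphic to a square with rows $1-pt^{-1}\Psi$ and $1-t^{-1}\Psi$. The operator $\Psi$ divides large pole orders by roughly $p$. So in each row we may restrict to the sections of bounded pole order, which form a finitely generated projective module.

It follows that $\Syn(M^\flat)$ is perfect and based over $B[[T]]$. By \eqref{e:KG}, so is $Q(\sigma,\fl)$. For commutative $B$ these bases are compatible with shrinking $\fl$ and with exact sequences in $\sigma$. Over $\cE/p^m$ the complex $\Syn(M^\flat)$ is acyclic, with torsion
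$$\vartheta:=\Delta^\flat(1/t)/\Delta^\flat(p/t),\qquad\Delta^\flat(s):=\det(1-s\Psi\,|\,M^\flat).$$
Thus the approximate torsions of $Q[-1]$ are the elements $\det X/(\Delta(t)\vartheta)$, where $X$ lifts $p-t\varphi$ on $H(\fl)$.

\subsubsection{Representations of finite image} Let $\sigma$ have finite image and rank $r$ over $O'$, let $d$ be large, and take $M=M(\sigma\otimes\eta)$. Under the residue pairing $\Psi$ is adjoint to $\varphi$, and the annihilator of $\fl_\infty$ is the lattice of sections regular at $\infty$. So Lemma \ref{l:trace} identifies $\Delta^\flat(s)/\Delta^\flat(ps)$ with the $L$-function of $Rj_*(\sigma\otimes\eta)^\vee$, where $j\colon\Gm\to\PP^1$. By Poincar\'e duality,
\begin{equation}\label{e:FE}L_{\Gm}(M,t/p)=\varepsilon(\sigma,\eta)\,\vartheta,\end{equation}
where $\varepsilon(\sigma,\eta)$ is the determinant of $-t/p$ times Frobenius on $\coh^1_c$.

We now use three results of \cite{De}. By 7.11, this determinant is a product of local constants $\varepsilon_0$. By 4.16, the constant at $0$ is $\det\sigma(\beta_v)^{-1}\varepsilon_0(\eta)^r$ for large $d$. By 5.10, the constant at $\infty$, formed with $dx/x$, is a product of tame Gauss sums which depends only on the action of inertia. Since $\tau_v(\eta)\tau_v(\eta^{-1})=q_v^{d+1}$, we get
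\begin{equation}\label{e:eps}\varepsilon(\sigma,\eta)=\fg(\sigma)\,t^{frd}\,\tau_v(\eta)^{-r}\det\sigma(\beta_v)^{-1},\end{equation}
where $\fg(\sigma)$ is the contribution of the tame Gauss sums. Inertia at $\infty$ acts through a group of order prime to $p$. So $\fg$ is a homomorphism on the Grothendieck group of representations over $\bar\FF_p$, equivariant for $\Gal(\bar\QQ_p/\QQ_p(\zeta_p))$. We take \eqref{e:eps} as the \emph{definition} of $\varepsilon(\sigma,\eta)$ for arbitrary continuous $\sigma$.

For a lattice $\fl$ with reduction $\bar\fl$, let $(p-1)\nu(\fl)$ be the index of the span of $\varphi\bar\fl$ in $\bar\fl$, measured as a (virtual) dimension over the residue field of $O'$. Frobenius pull-back multiplies degrees by $p$, so Riemann--Roch gives $N(\fl)=\nu(\fl)+\nu(\fl_\infty)-fr$. To find the valuation of $\fg(\sigma)$, we may take $\sigma$ tame and $d=1$. Then Frobenius acts on $\coh^1_c$ through classical Gauss sums, and Stickelberger's theorem reads $v_p(\fg(\sigma))=fr-\nu(\fl_\infty)$. Hence
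\begin{equation}\label{e:stick}N(\fl)+v_p(\fg(\sigma))=\nu(\fl).\end{equation}

\subsection{The exponent} Let $\eta$ belong to the equation $y^p-y=w$, with $\ord w=-d$, and let $\gamma$ generate its Galois group. Lift $w$ to $R_v$ without increasing its pole. Newton iteration in the lifted equation shows that $\varphi(y)$, $\gamma(y)$ and $\partial y$ have rate $O(d)$ in the basis $1,\dots,y^{p-1}$. Here and below in this subsection, implied constants depend only on $p$. The element
$$e_\eta:=\sum_{j=0}^{p-1}\eta(\gamma)^j\gamma^j(y^{p-1})\equiv-1\mod\pi$$
generates $M(\eta)$. The elements $e_\eta^{\pm1}$, $\varphi(e_\eta)/e_\eta$ and $\partial(e_\eta)/e_\eta$ have rate $O(d)$.

Given a basis of $M(\sigma)$, use its product with $e_\eta$ for $M(\sigma\otimes\eta)$, and put $\fl_\eta:=\fl(c_1md)$. We fix $c_1$, depending only on $p$, so that for large $d$ the lattice $\fl_\eta$ is small, and satisfies the bound in Proposition \ref{p:fredholm} if the basis of $M(\sigma)$ is overconvergent.

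\begin{lemma}\label{l:exponent} There is $m_0$, depending only on $p$, with the following property. Let $m\ge m_0$, let $B$ be a finite local flat $O/p^m$-algebra, and fix $\sigma$ over $B$ and a basis of $M(\sigma)$. For $d$ large, $p^{\lfloor m/4\rfloor-1}$ kills $\coh^1(Q(\sigma\otimes\eta,\fl_\eta))$, taken with coefficients in $B[[T]]$.
\end{lemma}

\begin{proof} This group is the cokernel of $\coh^1(\Syn(\fl_\eta))\to\coh^1_{\rm fl}(K_v,\sigma\otimes\eta\otimes\mu_{p^m})$. Work modulo a power of $T$, and let $K'/K_v$ be a finite Galois extension trivializing $\sigma$ and $t$. The power of $T$ affects only the unramified part of $K'$, so our estimates will be uniform in it. Let $K''=K'(y)$.

By local duality \cite[III.6.10]{Mi}, the cokernel of corestriction from $K'$ embeds in the dual of the invariants of a module on which $G_{K'}$ acts through $\eta^{-1}$. For large $d$ this character is non-trivial on $G_{K'}$, so $\pi$ kills the cokernel. Over $K'$, every multiple of $p$ is a corestriction from $K''^\times\otimes\sigma$, and corestriction turns $\gamma-1$ into $\eta(\gamma)^{-1}-1$. So $p^3$ times any class is a sum of corestrictions of elements $(\gamma u/u)\otimes s$, with $u\in K''^\times$.

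The ramification break of $K''/K'$ is $e(K'/K_v)d$ minus a constant. Thus $\ord(\gamma u/u-1)\ge d/2p$ for large $d$, the order being normalized on $K_v$. Hence $p^{j+3}$ times any class comes from units $u_1$ with $\ord(u_1-1)\ge p^jd/2p$. Lift $u_1$ to $\tilde u_1$ coordinatewise, using $1,\dots,y^{p-1}$ and a fixed basis for $K'$. Its Kummer cocycle is
$$\big(p^{-1}\log(\tilde u_1^{\,p}/\varphi\tilde u_1),\ \partial\tilde u_1/\tilde u_1\big),$$
which has order $\ge p^jd/2p-O(md)$ modulo $p^m$. Taking the trace and expressing it in our basis costs another $O(md)$, plus a constant depending on $\sigma$ which is less than $d$ for large $d$. The result lies in $\Syn(\fl_\eta)$ as soon as $p^j$ exceeds a fixed multiple of $m$. For large $m$ we can take $j=\lfloor m/4\rfloor-4$.
\end{proof}

\subsection{The value of the torsion}

\begin{proposition}\label{p:local} Let $\sigma\colon G_v\to\GL_r(O')$ be any continuous representation. Let $m\ge m_0$ and fix a basis of $M(\sigma)/p^m$. For $d$ large, the complex $Q(\sigma\otimes\eta,\fl_\eta)[-1]$ over $\cE/p^m$ has exponent $\le m/4$, and its approximate torsions lie in
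$$p^{N(\fl_\eta)}\,\varepsilon(\sigma,\eta)\,(1+p^{m/2}\cE).$$
\end{proposition}

\begin{proof} The first assertion is Lemma \ref{l:exponent}. Let $e_m(\sigma,\eta)$ be an approximate torsion divided by $p^{N(\fl_\eta)}\varepsilon(\sigma,\eta)$.

\emph{Step 1: passing to the limit.} Change the basis of $M(\sigma)$, or replace $m$ by $m+1$. For large $d$, the two lattices have a common small sublattice such that $\varphi$ vanishes on both quotients, in both rows. The quotient complexes are then represented by $p$ times an identity matrix. By Lemma \ref{l:approx}, $e_m$ changes by a factor $\equiv1\bmod p^{3m/4}$.

So, letting $m$ grow slowly with $d$, we get a family $e(\sigma)$ indexed by $\eta$, well defined up to families tending to $1$. We must prove that $e(\sigma)=1$. Using triangular bases, we see that $e$ is multiplicative in exact sequences. If $\sigma$ has finite image, then $e(\sigma)=1$ by Proposition \ref{p:fredholm} and \eqref{e:FE}.

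Let $\cE^*$ be the ring of families $(a_\eta)$ in $\cE$, modulo those which tend to $0$ as $d\to\infty$. It is flat and $p$-adically complete, hence topologically free over $O'$. Thus a series in $\cE^*[[y]]$ with infinitely many zeros in the open unit disc of $\bar\QQ_p$ is zero.

\emph{Step 2: analyticity.} Let $\sigma_y$ be a representation over $O'[[y]]$. We claim that there is $\Phi\in1+y\cE^*[[y]]$ with $e(\sigma_{y_0})=e(\sigma_0)\Phi(y_0)$ for all $y_0$ in the open unit disc. Apply Lemma \ref{l:exponent} to $B=O'[y]/(p^m,y^{m^2})$, and lift $p-t\varphi$ to a matrix $X(y)$ over $\cE[y]$. On the disc $v_p(y)\ge1/m$, the matrix $p^{\lfloor m/4\rfloor}X(y)^{-1}$ is analytic and integral. The factors $\Delta(t)$, $\vartheta$ and $\det\sigma_y(\beta_v)$ are units, and $\fg(\sigma_y)$ is constant. So $e_m(\sigma_y,\eta)/e_m(\sigma_0,\eta)$ is an invertible analytic function on this disc, with constant term $1$. Its $k$-th coefficient therefore has valuation $\ge-k/m$. The congruences of Step 1 hold uniformly on the disc. Hence the coefficients converge in $\cE^*$ as $m\to\infty$, which proves the claim.

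In particular, let $\chi$ be a character of finite order of an open subgroup $G'\subset G_v$, and let $a\in\Hom(G',\ZZ_p)$. The family $\Ind_{G'}^{G_v}(\chi\cdot(1+y)^a)$ has finite image whenever $1+y$ is a root of unity. So $\Phi=1$ for such \emph{monomial} families.

\emph{Step 3: the derivative vanishes.} Let $\sigma$ be a representation over $O'/p^m$ and $\xi\in\coh^1(G_v,\End\sigma)$. The associated deformation over the dual numbers gives a lifted matrix $X+\epsilon X'$. Let $z_\sigma(\xi)$ be the logarithmic derivative of $e_m$. It is the sum of $\Tr(X^{-1}X')$ and of integral terms coming from the unit factors. As $p^{\lfloor m/4\rfloor}X^{-1}$ is integral, the argument of Step 1 shows that $z_\sigma(\xi)$ is well defined modulo $p^{m/2}$ for large $d$, compatibly with increasing $m$. For $\sigma$ and $\xi$ over $O'$ it thus has a limit in $\cE^*[1/p]$.

Deforming in two variables shows that $z_\sigma$ is linear. For a block triangular deformation it is the sum over the diagonal blocks. Now take $h\colon\sigma'\to\sigma$ and $\xi\in\coh^1(G_v,\Hom(\sigma,\sigma'))$. On $\sigma\oplus\sigma'$, conjugation by $\left(\begin{smallmatrix}1&h\\0&1\end{smallmatrix}\right)$ carries $\left(\begin{smallmatrix}0&0\\\xi&0\end{smallmatrix}\right)$ to $\left(\begin{smallmatrix}h\xi&-h\xi h\\\xi&-\xi h\end{smallmatrix}\right)$. It follows that
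\begin{equation}\label{e:cyclic}z_\sigma(h\xi)=z_{\sigma'}(\xi h).\end{equation}

Let $\sigma'=O'[H]$ be the regular representation of a finite quotient $H=G_v/G'$, with $O'$ large. The group $\coh^1(G_v,\End\sigma')$ is spanned by classes $\Ind(a)\circ R_h$, where $a\in\Hom(G',O')$ and $R_h$ is right translation by $h\in H$. Such a class is induced from the preimage of $\langle h\rangle$. After inverting $p$, which \eqref{e:cyclic} permits, $\sigma'$ is the sum of the $\Ind\chi$ over the characters $\chi$ of $\langle h\rangle$. The off-diagonal blocks of the class contribute nothing. The diagonal blocks are combinations of tangent vectors to monomial families. So the limit $z_{\sigma'}$ is zero by Step 2. Classes modulo $p^m$ lift to $O'$, because $G_v$ has $p$-cohomological dimension $1$. Therefore $z_{\sigma'/p^m}\equiv0\bmod p^{m/2}$.

Now let $\sigma$ be arbitrary over $O'$. For a suitable $H$ there is a surjection $h\colon(\sigma'/p^m)^r\to\sigma/p^m$. By cohomological dimension again, every class in $\coh^1(G_v,\End\sigma/p^m)$ has the form $h\xi$. By \eqref{e:cyclic}, $z_\sigma\equiv0\bmod p^{m/2}$. This holds for every $m$, so $z_\sigma=0$.

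\emph{Step 4: conclusion.} By Step 3, in every family $\Phi'$ vanishes at every point, so $\Phi=1$. Let $\varpi$ be a uniformizer of $O'$. Two representations that agree modulo $\varpi$ define one over $O'[[y]]/(y(y-\varpi))$. This lifts to $O'[[y]]$, since homomorphisms from $G_v$ lift through pro-$p$ kernels. Thus $e(\sigma)$ depends only on the reduction of $\sigma$. For the same reason, every representation over $\bar\FF_p$, and every exact sequence of them, lifts to characteristic zero. So $e$ is a homomorphism on the Grothendieck group of representations over $\bar\FF_p$. By Brauer's theorem on the surjectivity of the decomposition map, this group is generated by reductions of representations of finite image. Hence $e=1$.
\end{proof}

\section{The Main Conjecture}

\subsection{The Selmer complex}\label{su:selmer} For $v\in Z$ put $V_v:=V_v(n_0)$. For $v\in S$ let $D_v^\circ\subset D_v$ be the Dieudonn\'e module of the connected part of $A[p^\infty]$ over $K_v$. For $\sigma$ unramified outside $S$, let $P(\sigma)$ be the fibre of
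$$\Syn(M)\oplus\bigoplus_{v\in S}\Syn(D_v^\circ\otimes M(\sigma))\oplus\bigoplus_{v\in Z}(\bV_v(n_0)\hat\otimes_{\La_v}\sigma_v)[-1]\longrightarrow\bigoplus_{v\in\Sigma}\Syn(M_v).$$
Here $\sigma_v$ is the summand of $\sigma$ fixed by the prime-to-$p$ part of $\Fr_v$ when $\Fr_v$ has pro-$p$ image. In general we replace $\La_v$ and $\bV_v$ by their analogues for the unramified extension generated by the $\ZZ_p$-extension and the splitting field of that prime-to-$p$ part. The statements of \S\ref{su:points} and their proofs hold for these analogues, one character of the prime-to-$p$ part at a time. The maps at $Z$ lift the Kummer maps. By projectivity such liftings exist and are unique up to homotopy. Normalize Haar measure by $\vol\A(\fm_v)=q_v^{-g}$, and put
$$e_Z(\rho):=\prod_{v\in Z}\vol(V_v)^{-r}\,L_v(A,\rho,1)^{-1}.$$
By the Weil bounds this number is non-zero.

We have $\coh^0(P(\sigma))=0$, because $Z\neq\emptyset$. Let $\sigma$ be finite and killed by $p^m$. By flat duality \cite[III.6.10, III.8.2]{Mi}, $\coh^3(P(\sigma))$ is dual to the group of sections of $A^t[p^m]\otimes\sigma^\vee$ over $U$ which lie in the multiplicative part at each $v\in S$. A connected finite group scheme has no non-zero point over a field. So $\coh^3=0$ if $S\ne\emptyset$. If $S=\emptyset$, then $\coh^3(P(\rho))$ is finite for every Artin representation $\rho$.

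\subsection{Interpolation} Here we prove Theorem \ref{t:nc}(1), and Theorem \ref{t:limit} for ordinary $A$. We may enlarge $L$ so that every $\eta$ is a character of $\Gamma$. Changing $\psi_v$ multiplies \eqref{e:Lstar} by $\det(\rho\otimes\eta)(u)$ for some $u\in\La^\times$, so we may use the characters $\psi_v$ of Section \ref{s:local}. If $S=\emptyset$, read $\eta=1$ below.

\subsubsection{A basis at finite level} Fix a large $m$ and a finite quotient $G$ of $\Gamma$, and let $B:=(O/p^m)[G][[T]]$. For $v\in Z$ take $\fl_v=\fl_v(n)$ with $n=\lceil cm\rceil$, where $c$ is large enough for Proposition \ref{p:fredholm} and Corollary \ref{c:kummer}. Let $Q_v[1]$ be the derived base change of $\bV_v(n_0)/\bV_v(n)$ to $B$. That module is a successive extension of $gf_v(n-n_0)$ copies of $\La_v/p$, which gives $Q_v$ a basis. It is killed by $p^{O(\log n)}$, so the exponent is $\le m/4$.

For $v\in S$, the module $D_v^\circ=M(\rho_A)$ is the graph of a map $D_{0,v}\to D_{1,v}$. Multiply $e_1,\dots,e_g$ by a power of $x$, depending only on $m$, so that the matrix of this map has no pole modulo $p^m$. Let $\fl_v$ be a small lattice for the product of this basis with a basis of $M(B)_v$. It is compatible both with $D_0\oplus D_1$ and with $D_v^\circ$; let $\fl_v^\circ$ be its connected part. On $\fl_v/\fl^\circ_v$ both rows are bijective, so $\Syn(\fl_v^\circ)\simeq\Syn(\fl_v)$. With $Q_v:=Q(\rho_A\otimes B,\fl_v^\circ)$, Corollary \ref{c:kummer} gives a triangle
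\begin{equation}\label{e:triangle}\bigoplus_{v\in\Sigma}Q_v[-1]\longrightarrow P(\fl)\longrightarrow P(B).\end{equation}
Thus $P(B)$ is perfect and acquires a basis. Passing to the limit of minimal models, $P(\La[[T]])$ is perfect and has class zero in $K_0$. We fix a reference basis of it. If $S\neq\emptyset$, it has amplitude $[1,2]$ by \S\ref{su:selmer}.

After specialization to a commutative ring, the basis given by \eqref{e:triangle} does not depend on the lattices at $S$. Indeed, shrinking $\fl_v$ to a much smaller $\fl_v'$ changes the middle term by $\Syn(\fl_v)/\Syn(\fl_v')$, and the left term by the connected part of this complex. Both carry their canonical bases. Their quotient has torsion $1$, since $F$ and $\varphi$ are strictly triangular for the filtration by the order.

\subsubsection{The congruence} Let $\rho$ and $\eta$ factor through $G$, and specialize along $\rho\otimes\eta$ to $\cE/p^m$. By the preceding remark we may use at $v\in S$ the lattices $\fl_\eta$ built from an overconvergent basis of $M(\rho)_v$. Suppose that all $d_v$ exceed a bound $d(\rho,m)$, which does not depend on $G$. Then Propositions \ref{p:fredholm} and \ref{p:local} apply, and Lemma \ref{l:approx} gives, modulo $p^{m/2}\cE$,
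\begin{equation}\label{e:cong}
[P(\rho\otimes\eta)]\equiv\frac{p^{N(\fl)}\,L_U(M,t/p)}{\prod_{v\in Z}q_v^{gr(n-n_0)}\ \prod_{v\in S}p^{N(\fl_v^\circ)}\varepsilon(\rho_A\otimes\rho,\eta)}.
\end{equation}
Define $L^*_Z(\rho,\eta,t)$ by \eqref{e:Lstar}, with $L(A,\rho\otimes\eta,1)$ replaced by
$$t^{-gr\sum_{S} f_vd_v}\,L_U(M,t/p)\prod_{v\in Z}\vol(V_v)^{-r}.$$
For large $d_v$ the Euler factors at $S$ are trivial, so its value at $t=1$ is $e_Z(\rho\otimes\eta)L^*(\rho,\eta)$. By \eqref{e:eps}, the right side of \eqref{e:cong} is $w(\rho)L^*_Z(\rho,\eta,t)$. The constant $w(\rho)$ is made of powers of $p$ and $\pi$ and of the $\fg(\rho_A\otimes\rho)$.

We claim that $w(\rho)$ is a unit. The reduction of the $D_0$-part of $\fl_v$ is the product of a lattice of colength $i_v$ in $\Lie(\A)_v$ with a lattice $\fn_v$ for $M(\rho)$. Riemann--Roch and \eqref{e:stick} give
\begin{align*}
N(\fl)&=r\,v_p(q)\,(\delta+g(\kappa-1))+r\sum_{v\in\Sigma}f_vi_v+g\sum_{v\in S}\nu(\fn_v),\\
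N(\fl_v^\circ)+v_p(\fg(\rho_A\otimes\rho))&=rf_v\Big(i_v+\frac{h_v}{p-1}\Big)+g\,\nu(\fn_v)\qquad(v\in S).
\end{align*}
The second line uses that $\varphi$ on $D_v^\circ/p=\Lie(A)$ is the $p$-th power map. For $v\in Z$ we have $\vol V_v(n)=q_v^{-i_v}$. The claim follows.

The integer $N(\fl)-\sum_S N(\fl^\circ_v)$ can be computed with the lattices over $B$. So $w$ is a unit-valued homomorphism on the Grothendieck group of $\bar\FF_p[G]$-modules, Galois equivariant over $\QQ_p(\zeta_p)$. Every such homomorphism comes from $K_1(O[G])$. Indeed, the endomorphism ring of an indecomposable projective contains the unramified extension of $O$ with the same residue field. The units of that ring realize arbitrary equivariant values on the corresponding absolutely simple modules, and the value $1$ on the others. We may therefore modify the basis of $P(B)$ so that
\begin{equation}\label{e:cong2}[P(\rho\otimes\eta)]\equiv L^*_Z(\rho,\eta,t)\mod p^{m/2}\cE\end{equation}
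for all $\rho,\eta$ factoring through $G$ with $d_v\ge d(\rho,m)$ for all $v\in S$.

\subsubsection{The limit} Consider the units $u\in\La[[T]]^\times$ such that $u$ times the reference basis satisfies these congruences. They form a closed non-empty set, which shrinks as $G$ grows. By compactness some $u_m$ works for all $G$. Let $u$ be a cluster point of the $u_m$.

Suppose $S=\emptyset$. Then $u$ satisfies \eqref{e:cong2} for every $m$, so equality holds. Both sides are regular at $T=0$, because $\coh^3(P(\rho))$ is finite there. Setting $T=0$ proves Theorem \ref{t:nc}(1) in this case.

Suppose $S\ne\emptyset$. For large $d_v$ the function $L_U(M,t)$ is a polynomial. So both sides of \eqref{e:cong2} lie in $O'[[T]][1/p]$, and we may put $T=0$. Let $\Theta_m$ and $\Theta$ be the matrices over $\La$ attached to $u_m$ and $u$. For any square matrix $\Xi$ over $\La$, the function $\eta\mapsto\det(\rho\otimes\eta)(\Xi)$ on $E$ is an $O'$-linear combination of characters of $E$. Hence
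\begin{equation}\label{e:average}\sum_{\eta\in E}\det(\rho\otimes\eta)(\Xi)\equiv0\mod|E|.\end{equation}
Let $m'\ge m$. Choose $E$ large, with all non-trivial members highly ramified. By \eqref{e:cong2} and \eqref{e:average}, we get $\det\rho(\Theta_m)\equiv\det\rho(\Theta_{m'})\bmod p^{m/2}$ for \emph{every} $\rho$. The same then holds with $\Theta$ in place of $\Theta_{m'}$. Applying this to $\rho\otimes\eta$ gives
$$\det(\rho\otimes\eta)(\Theta)-e_Z(\rho\otimes\eta)L^*(\rho,\eta)\longrightarrow0\qquad(\eta\to\infty).$$
The non-zero number $e_Z(\rho\otimes\eta)$ depends only on $(\eta(\Fr_v))_{v\in Z}$. So the function $\rho\mapsto\det\rho(\Theta)/e_Z(\rho)$ satisfies \eqref{e:interp}. It also satisfies \eqref{e:average}, up to a denominator independent of $E$. It is therefore the limit in Theorem \ref{t:limit}. This completes the proof. \qed

\subsection{Non-ordinary varieties} Let $A$ be non-ordinary and $S\ne\emptyset$. The next two propositions prove Theorem \ref{t:nc}(2) and the remaining cases of Theorems \ref{t:limit} and \ref{t:summary}.

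\begin{proposition} For fixed $\rho$ there is $\epsilon>0$ such that $v_p(L^*(\rho,\eta))\ge\epsilon\sum_{v\in S} d_v-O(1)$ as $\eta\to\infty$.
\end{proposition}

\begin{proof} Let $I\supset pD$ be the $R$-span of $\varphi(D)$, and put $D':=I+p^{1/2}D$ over $R[p^{1/2}]$. This lattice is stable under Frobenius and Verschiebung. So the generic elementary divisors $p^{\lambda_j}$ of $\varphi$ on $D'$ satisfy $0\le\lambda_j\le1$ and $\sum_{j=1}^{2g}\lambda_j=g$. The number of $j$ with $\lambda_j=0$ is the generic rank of $\varphi^2$ on $D/p$, which is less than $g$. Hence some $\lambda_j$ is not an integer, and
\begin{equation}\label{e:gain}\textstyle\sum_j(1-\lambda_j)^2<g.\end{equation}
After shrinking $U$, choose an overconvergent basis of $D'$ in which the $j$-th row of $\varphi$ is divisible by $p^{\lambda_j}$.

At $v\in S$ let $\eta$ belong to $y^p-y=\sum_{0\le i\le d_v}a_ix^{-i}$. By \cite{Dw}, $M(\eta)_v$ has a generator on which $\varphi$ acts by $\prod_i\mathrm{AH}(\pi_0[a_i]x^{-i})$. Here $\mathrm{AH}$ is the Artin--Hasse series and $v_p(\pi_0)=1/(p-1)$. Put $b_v:=1/((p-1)d_v)$ for $v\in S$, and let $b_v>0$ be a small constant for $v\in Z$. Apply $\varphi$ to a monomial of exponent $i$ in $(D'\otimes M(\rho\otimes\eta))_v$. The coefficient of exponent $k$ in the $j$-th component has valuation $\ge\lambda_j+(pi-k-c)b_v$, with $c$ independent of $\eta$.

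Use a basis of $(\bigoplus M_v)/M$ as in Proposition \ref{p:fredholm}, respecting the $2g$ components. The reduction of $M$ does not depend on $\eta$, so the head can be taken to consist of boundedly many monomials of bounded exponent. The entry from $(v,i)$ to $(v',k,j)$ then has valuation $\ge\lambda_j+(pi-c)b_v-kb_{v'}$, after increasing $c$. So a principal minor has valuation at least $\sum(\lambda_j+((p-1)i-c)b_v)-O(1)$, the sum being over its indices. It follows that every coefficient of $\Delta(t/p)$ has valuation at least
\begin{multline*}-r\sum_{v\in S}f_v\sum_j\sum_{i\ge0}\max\Big(0,\,1-\lambda_j-\frac i{d_v}+cb_v\Big)-O(1)\\
=-\frac r2\sum_j(1-\lambda_j)^2\sum_{v\in S}f_vd_v-O(1).\end{multline*}
By Lemma \ref{l:trace} the same bound holds for the coefficients of the polynomial $L_U(M,t/p)$, hence for its value at $t=1$. The omitted Euler factors take finitely many values. Since $v_p(\tau_v(\eta))=f_v(d_v+1)/2$, the result follows from \eqref{e:gain}.
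\end{proof}

For arbitrary $A$ and $S$, let $X'$ be the Pontryagin dual of $\coh^1$ of the Selmer complex of $A[p^\infty]$ over $L$. The definition of that complex gives an exact sequence
\begin{equation}\label{e:XX}0\to X(A/L)\to X'\to\bigoplus_{v\in\Sigma}W_v\to A(L)[p^\infty]^\vee\to0.\end{equation}
Here $W_v$ is induced from the decomposition group of a place $w\mid v$. For $v\in S$ it is induced from $\coh^0(L_w,A[p^\infty]^{\et})^\vee$, and for $v\in Z$ from the dual of $(A(L_w)/V_v(L_w))[p^\infty]$. These modules are finitely generated. In the setting of Theorem \ref{t:summary} they are torsion.

\begin{proposition} If $A$ is not ordinary and $S\neq\emptyset$, then $X(A/L)$ is not finitely generated. In the setting of Theorem \ref{t:summary} it is not torsion.
\end{proposition}

\begin{proof} By \eqref{e:XX} it suffices to treat $X'$. After a finite extension of $K$ we may assume that $\Gamma$ is pro-$p$. Since $\coh^0$ vanishes, the generators of $X'$ are counted by $\coh^1(P(\FF_p))$, and its relations by a subspace of $\coh^2(P(\FF_p))$. It is enough to show that the first group is infinite and the second finite.

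For $v\in S$ and large $n$, the group $V_v(n)$ maps to zero in $\coh^1(K_v,A[p]^{\et})$. So there is a map $P^{\rm cl}\to P(\FF_p)$, and $P^{\rm cl}$ has finite cohomology. The cone has $\coh^2=\bigoplus_S\coh^2(K_v,A[p]^0)$, which is finite. Its $\coh^1$ is the sum of the cokernels of $V_v(n)\to\coh^1(K_v,A[p]^0)$.

Suppose that one such cokernel is finite. By local duality \cite[III.6.10, III.7.8]{Mi}, a subgroup of finite index in $A^t(K_v)$ then maps to zero in $\coh^1(K_v,A^t[p]/A^t[p]^{\rm mult})$. So it lifts through the isogeny $A^t/A^t[p]^{\rm mult}\to A^t$ induced by $p$. As $A$ is not ordinary, this isogeny is inseparable, and its image on $K_v$-points has measure zero. This is a contradiction.
\end{proof}

\subsection{The characteristic element}

\subsubsection{The value of $\star_{A,L}$} Let $L/K$ be as in Theorem \ref{t:summary}. Write $f_Y$ for a characteristic element of $Y$, and $\sharp$ for the involution $\gamma\mapsto\gamma^{-1}$. Let $m_v$ be the Tamagawa number at $v$. Put $\nabla_{A,L}:=(f_{A^t(L)[p^\infty]^\vee})^\sharp$ if $S=\emptyset$, and $\nabla_{A,L}:=1$ otherwise. We define
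\begin{equation}\label{e:star}
\star_{A,L}:=\frac{\prod_{v\in S}f_{W_v}\cdot\prod_{v\text{ split completely in }L}m_v}{f_{A(L)[p^\infty]^\vee}\cdot\nabla_{A,L}}.
\end{equation}
The denominator is a unit if $d\ge2$. The factor $f_{W_v}$ is a unit unless the decomposition group at $v$ has rank one.

\begin{proof}[Proof of Theorem \ref{t:summary}] Uniqueness is clear, and we may assume that $A$ is ordinary or $S=\emptyset$. Give $P=P(\La)$ the basis of Theorem \ref{t:nc}(1). By \S\ref{su:selmer}, $\coh^3(P)$ has characteristic element $\nabla_{A,L}$, and its support contains no character of finite order. Away from this support $P$ has amplitude $[1,2]$. So it has a torsion $[P]\in Q(\La)$, with $\omega([P])=e_Z(\omega)\cL(\omega)$. The factor of $e_Z(\omega)$ at $v$ is $\omega(e_v)$, for a polynomial $e_v$ in $\Fr_v$. Put $\cL_{A/L}:=[P]/\prod_{v\in Z}e_v$.

After extension of scalars to $O$, the Selmer complex of $A[p^\infty]$ over $L$ is $P\otimes^{\mathbb L}\La^\vee$. Hence $X'\otimes O=\coh^{-1}R\Hom_\La(P,\La)$. So $X'$ is torsion if and only if $[P]\ne0$. In that case, localization at the primes of height one gives $[P]\equiv f_{X'}/\nabla_{A,L}$ modulo units.

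By \eqref{e:XX}, it remains to compute $f_{W_v}$ for $v\in Z$. If $v$ splits completely, it is $[A(K_v):V_v]=m_ve_v$. Otherwise the component group contributes a pseudo-null module, and $\A(\fm_v)/V_v$ contributes its order. In the special fibre, a unipotent part of dimension $j$ contributes $q_v^{j}$, and the torus contributes a unit. The abelian part contributes $\prod_i(\beta_i-\Fr_v)$, where the $\beta_i$ are its Frobenius eigenvalues, as in \cite[\S2.2]{LLTT}. The product of these factors is $e_v$ up to a unit. This gives \eqref{e:star}.
\end{proof}

\subsubsection{Non-vanishing}

\begin{proposition}\label{p:nonzero} Suppose that $A$ has good ordinary reduction outside $S$ and that $L\supset K_\infty$. Then $X(A/L)$ is finitely generated over $\ZZ_p[[\Gal(L/K_\infty)]]$. In particular, in the setting of Theorem \ref{t:summary} we have $\cL_{A/L}\ne0$.
\end{proposition}

\begin{proof} We may assume that $\Gamma$ is pro-$p$. By \eqref{e:XX} and Nakayama's lemma, it suffices to show that the Selmer complex of $A[p]$ over $K_\infty$ has finite $\coh^1$. Let $Y$ be the base change of $C-S$ to the constant field of $K_\infty$. Up to a finite kernel, this $\coh^1$ embeds in the group of classes in $\coh^1_{\rm fl}(Y,A[p])$ whose image in $\coh^1(Y,A[p]^{\et})$ is locally trivial above $S$.

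Pass to a finite \'etale Galois covering of $Y$ over which $A[p]^{\et}\simeq(\ZZ/p)^g$ and $A[p]^0\simeq\mu_p^g$. The \'etale images become $(\ZZ/p)^g$-torsors over a proper curve, so they are finite in number. The classes with trivial \'etale image come from $\coh^1_{\rm fl}(Y,A[p]^0)$. This group is finite, because on the covering the units modulo $p$-th powers and the $p$-torsion of the Picard group are finite.
\end{proof}

\end{document}
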